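\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\DD}{\mathbb D}
\newcommand{\BB}{\mathbb B}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\LL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\ba}{\mathsf a}
\newcommand{\bb}{\mathsf b}
\newcommand{\bw}{\mathsf w}
\newcommand{\bp}{\mathsf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Divergent Time Averages]{Divergent Time Averages for the Lorenz Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The statistics of a dynamical system are defined by time averages along its orbits. Martens and Winckler showed that these averages may fail to exist for interval maps of Lorenz type. We show that they may fail to exist for the Lorenz equations themselves. For a dense subset of an open set of positive parameters, there is an open set of initial conditions along which the average of the first coordinate oscillates forever between positive and negative values. This set comes from a wandering domain of a return map. The known construction of such domains within a given family uses five parameters, and the Lorenz equations have three. The main technical ingredient is a way of making an orbit sensitive to the parameters without expanding it, by leading it along the edge of its own past. The proof does not use a computer.
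\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

The Lorenz equations
\begin{equation}\label{lorenz}
\dot X=\sigma(Y-X),\qquad \dot Y=rX-Y-XZ,\qquad \dot Z=XY-bZ,
\end{equation}
with $\sigma,r,b>0$, were introduced as a model of convection \cite{Lo}. Their solutions cannot be predicted for long, but one hopes that their statistics can be. That is, time averages should exist for almost every initial condition and be described by physical measures. On the attractor at the classical values $(\sigma,r,b)=(10,28,8/3)$ this is true, by the work of Tucker \cite{T}. The question studied here is whether it is true for all parameters.

An orbit whose time averages diverge is said to have historic behavior \cite{R}. Takens \cite{Ta} asked how persistently this can happen on a set of positive measure. It does happen for some quadratic interval maps \cite{HK}. Martens and Winckler \cite{MW} showed that it happens for some infinitely renormalizable Lorenz maps, which are one-dimensional models of flows such as \eqref{lorenz}. There are three obstacles to passing from these models to the equations.

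The first is the source of contraction. The maps in \cite{MW} contract near their discontinuity. In the chaotic regimes of \eqref{lorenz} the passage near the origin expands instead. Contraction has to come from folds of the return map, and in the presence of folds there is no reduction to one dimension.

The second is the number of parameters. Folds of surface maps can produce wandering domains with historic behavior. This was discovered by Colli and Vargas \cite{CV} and extended to all dissipative Newhouse domains by Kiriki and Soma \cite{KS}, using infinite-dimensional perturbations. Berger and Biebler \cite{BB} proved that five parameters suffice, provided that they unfold five tangencies independently. Their scheme rests on an inequality between exponents which has no solution when there are only three.

The third is that the folds have to be found in the equations, and the parameters have to act on them independently.

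\begin{mainthm}
There is a nonempty open set of parameters $(\sigma,r,b)\in(0,\infty)^3$ with a dense subset for which the following holds. There is a nonempty open set of initial conditions in $\mathbb R^3$ whose solutions of \eqref{lorenz} satisfy
\[
\liminf_{t\to\infty}\frac1t\int_0^tX(s)\,ds\;<\;0\;<\;\limsup_{t\to\infty}\frac1t\int_0^tX(s)\,ds .
\]
In particular, the basins of all physical measures together miss an open set.
\end{mainthm}

The parameters have $b$ small, $\sigma\asymp b^{-1}$ and $r\asymp b^{-2}$. We do not claim that they form a set of positive measure, nor that averages diverge almost everywhere. Other parts of the phase space may contain ordinary attractors.

Section \ref{prelim} collects the tools: thick horseshoes, branches and folds. It also introduces the conditions on a three-parameter family of surface maps under which the construction works.

In \S\ref{tang} these conditions are verified for \eqref{lorenz}. The solutions alternate between long drifts near the $Z$-axis and fast jumps. This picture, with its return map with many cusps, was found by Fowler and McGuinness \cite{FM} through formal asymptotics at large Prandtl number. We use an analytic version of it to obtain three independent homoclinic tangencies.

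The example is built in \S\ref{construc}. As in \cite{CV,KS,BB}, a small box is sent through an infinite chain of folds, each of which squares its size. To aim the box at the next fold one must move the parameters, and the earlier folds leave very little room for this. In \cite{BB} the small available motion is magnified by hyperbolic expansion, which also magnifies the box. The new idea is to let the box pass a second time through the most recent folds, slightly off center. This magnifies the effect of the parameters, while the folds cancel almost all of the expansion. Such passages also take a very long time. Repeating them, alternately on the two wings of the flow, makes the averages oscillate. This last step follows the idea of \cite{MW} of shadowing two measures in turn for ever longer times.

\section{Branches, Folds and Preliminaries}\label{prelim}

\subsection{Families of maps}

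Let $\Sigma=\Sigma_+\sqcup\Sigma_-$ consist of two planar domains, called the \emph{sides}, which are exchanged by an analytic involution $\iota$. Let $f=f_p$ be a real-analytic family of diffeomorphisms from an open subset of $\Sigma$ into $\Sigma$, commuting with $\iota$, with $p$ in an open subset of $\mathbb R^3$. A parameter is \emph{admissible} if the following holds.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} There is a horseshoe $\Lambda\subset\Sigma_+$, containing a fixed point $Q$, with
\[
\max_\Lambda|\det Df|\cdot\Big(\max_\Lambda\|Df\|\Big)^{10^7}<1 .
\]
\item\label{F2} $W^u(Q)$ has a transverse intersection with $W^s(\iota Q)$.
\item\label{F3} $Q$ has three quadratic homoclinic tangencies with orbits in $\Sigma_+$, and their splitting parameters are local coordinates on the parameter space.
\end{enumerate}

\subsection{Thick horseshoes}

For the thickness of Cantor sets and of basic sets, and for its continuity, see \cite[Ch.~4]{PT}. The Gap Lemma states that two Cantor sets on the line, whose thicknesses have product larger than $1$, intersect unless one lies in a component of the complement of the other. The following theorem is due to Newhouse \cite{N}. For this form see \cite[\S\S6.3--6.5]{PT} and \cite[\S3]{KS}.

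\begin{thm}\label{newhouse}
Let a smooth one-parameter family of surface diffeomorphisms unfold generically a quadratic homoclinic tangency of an area contracting saddle $Q$, which belongs to a horseshoe. For every $\tau$ there are parameters arbitrarily close to the tangency with a basic set $\Lambda'$, homoclinically related to $Q$, whose local stable thickness exceeds $\tau$. Moreover, $W^u(Q)$ has a quadratic tangency with the stable manifold of a periodic point of $\Lambda'$, and this tangency unfolds generically. All these orbits lie in any given neighborhood of the horseshoe and the original orbit of tangency.
\end{thm}

The linearizing coordinates used in \cite{PT} exist in our situation, because \ref{F1} excludes resonances of low order.

\begin{lem}\label{dense}
Arbitrarily close to an admissible parameter there are
\begin{enumerate}
\item admissible parameters with a basic set $\Lambda'\subset\Sigma_+$ as above, for any given $\tau$;
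\item open sets in which admissible parameters are dense.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Theorem \ref{newhouse} to one tangency, along the curve of parameters on which the other two persist. The new tangency is independent of these two. By the Inclination Lemma it is approximated by homoclinic tangencies of $Q$, with $C^1$-close splitting parameters. This proves (1).

For (2), treat each of the three tangencies in this way, with $\tau$ large. We get three independent tangencies of $W^u(\Lambda)$ with stable laminations of thick sets. Unfold the first so that the two Cantor sets along its line of tangencies become linked. This is an open condition, so we can do the same for the second and then for the third. In the resulting open set the Gap Lemma gives three independent tangencies for every parameter. Approximate them by tangencies of $Q$ as before.
\end{proof}

\subsection{Branches}

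Fix a parameter as in Lemma \ref{dense}(1). The number $\tau$ will be specified in Lemma \ref{leaf}. We identify $\Sigma_-$ with $\Sigma_+$ by $\iota$, and keep track separately of the side on which an orbit lies.

Let $\DD$ be the unit disc and $\BB=\DD\times\DD$ a small complex box, with coordinates $(x,y)$, around a periodic point $P\in\Lambda'$. The unstable direction is horizontal. A \emph{branch} $\ba$ over a set of complex parameters is an iterate given in the form
\[
f^N\big(\XX(x',y),y\big)=\big(x',\YY(x',y)\big),\qquad (x',y)\in\BB .
\]
Here $\XX$ and $\YY$ are holomorphic in $(x',y,p)$, bounded by $1/2$, and real for real arguments. The intermediate iterates must stay in a fixed compact part of the complexified domain of $f$. Such representations are standard, see \cite{HO,PY,BB}.

We call $N$ the \emph{length} of $\ba$. The graphs of $\XX(x',\cdot)$ are its \emph{vertical curves}, and the graphs of $\YY(\cdot,y)$ are its \emph{horizontal curves}. The function $\XX(\cdot,y)$ is univalent. The \emph{cost} of $\ba$ is
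\[
|\ba|=\sup_{|x'|,|y|\le1/2}\log\frac1{|\partial_{x'}\XX|}.
\]
Branches can be composed. We write $\ba\bb$ for $\ba$ followed by $\bb$. Then $|\ba\bb|\le|\ba|+|\bb|+O(1)$.

A \emph{leaf} is a holomorphic graph $y=\ell(x)$ over $\DD$ with $|\ell|<1/2$. It meets the vertical curve with index $x'$ in one point. We denote the first coordinate of that point by $\chi_\ba(x')$. So $\chi_\ba$ is univalent, and its inverse is the action of $\ba$ on the leaf.

Distortion will be controlled by the Koebe Lemma and by Harnack's inequality, the latter in the following form. If $h$ is holomorphic with $0<|h|\le C$, then $\log(C/|h|)$ changes by a factor $1+O(d)$ between points at Kobayashi distance $d\le1$. In particular, $h$ is constant up to a factor $1+o(1)$ on a set whose Kobayashi diameter is $o(1/\log(C/|h|))$.

The sets $\Lambda$ and $\Lambda'$, together with finitely many transverse connections, lie in one hyperbolic set. Its orbit segments from $\BB$ to $\BB$ give the \emph{basic branches}. They are defined over a fixed complex ball $\mathcal U$ of parameters, they have bounded distortion, and their length is comparable to their cost. We choose $P$ near a small piece of $\Lambda'$ of thickness larger than $\tau$, and scale the box to this piece. The theory of hyperbolic sets then gives the following.

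\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} There is a family $\cS$ of vertical stable curves of $\Lambda'$, depending holomorphically on $p$. For real $p$ it meets each leaf $\ell$ of \ref{B2} in a Cantor set $K(\ell)\subset[-\frac14,\frac14]$ of thickness at least $\tau/2$, whose convex hull contains $[-\frac15,\frac15]$. Given a curve of $\cS$, a real $p$ and $n\geq 1$, there is a basic branch of cost $n+O(1)$ whose vertical curves are $O(e^{-n})$-close to that curve. For the stable curve $\gamma_P\in\cS$ of $P$, these are the powers of one branch $\bp$.

\item\label{B2} There is a family $\LL$ of disjoint unstable leaves of $\Lambda$, depending holomorphically on $p$, such that $\log|\ell-\ell'|$ has uniformly bounded oscillation in $x$. There are $\tau_0,C_0>0$, \emph{independent of $\tau$}, with the following property. For real $x$ and $p$, for $\ell\in\LL$ and all small $d$, the set $\{\ell'(x):\ell'\in\LL\}$ contains a Cantor set of thickness at least $\tau_0$ on one side of $\ell(x)$. Its diameter, and the distances of its points to $\ell(x)$, lie in $[d/C_0,d]$.

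\item\label{B3} For $\ell\in\LL$ and $\eta>0$ there is a basic branch of cost at most $10^{-7}\log(1/\eta)+O(1)$ whose horizontal curves are $\eta$-close to $\ell$.

\item\label{B4} There are a real $p_*\in\mathcal U$, a leaf $\ell_*\in\LL$ and three iterates $\Phi_0,\Phi_1,\Phi_2$ of $f$, called \emph{folds}. Each is defined near a point of $\ell_*$ with $|x|<\frac1{10}$. At $p_*$ it maps $\ell_*$ to a curve with a quadratic tangency to $\gamma_P$ in $\{|y|<\frac12\}$. The three splitting parameters $\mu_0,\mu_1,\mu_2$ are coordinates near $p_*$.

\item\label{B5} There is a basic branch, the \emph{flip}, which ends on the side opposite to the one on which it starts. The folds and the branches in \ref{B1} and \ref{B3} stay on one side.
\end{enumerate}

The family $\LL$ is obtained by iterating a small piece of $W^u_{loc}(\Lambda)$ along a connection from $Q$ to $P$. Holonomies are $C^1$, so at small scales $\LL$ has the geometry of $\Lambda$. This is why $\tau_0$ and $C_0$ depend only on $\Lambda$. For \ref{B3}, follow the past of $\ell$ in $\Lambda$ and use \ref{F1}. For \ref{B4}, note that iterates of $\ell_*$ accumulate on $W^u(Q)$ and preimages of $\gamma_P$ accumulate on $W^s(Q)$, and use \ref{F3}. The flip comes from \ref{F2}.

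\subsection{Folds}

Let $\Phi$ be one of the folds, $\ba$ a branch and $\ell$ a leaf. Let $F^\ell(x)$ be the first coordinate of the image of $(x,\ell(x))$ under $\Phi$ followed by $\ba$. Throughout, $\delta$ is a small absolute constant.

\begin{lem}\label{fold}
Let $p$ be close to $p_*$, let $\ell\in\LL$ be close to $\ell_*$, and let the vertical curves of $\ba$ be close to $\gamma_P$. Write $o(1)$ for terms which tend to zero with these distances. Suppose that $F=F^\ell$ has a critical point $c$ with critical value $V$, where $|V|\le\frac12$. Then there is $\lambda$ with the following properties.
\begin{enumerate}
\item For $|\lambda||x-c|^2\le10\delta$,
\begin{equation}\label{normal}
F(x)=V+\lambda(x-c)^2\big(1+O(|F(x)-V|)+o(1)\big),
\end{equation}
where the constant in $O(\cdot)$ is absolute. Up to a factor $1+o(1)$ and a nonzero constant, $1/\lambda$ equals $\partial_{x'}\XX(V,y)$, where $y$ is the height of $\Phi(c,\ell(c))$.
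\item Moving the initial point vertically by $\eta=o(1/|\lambda|)$ changes $F$ by $O(|\lambda|\eta)$.
\item If $\ell',\ell''\in\LL$ are $o(1/|\lambda|)$-close to $\ell$, then their critical values satisfy
\[
V(\ell')-V(\ell'')=(1+o(1))\,\beta\lambda\,(\ell'-\ell'')(c),
\]
where $\beta\ne0$ depends only on $\Phi$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Phi=(\Phi^x,\Phi^y)$. The point $(x,y)$ is sent to a point with first coordinate $x'$ if and only if
\[
G(x,y,x'):=\Phi^x(x,y)-\XX\big(x',\Phi^y(x,y)\big)=0 .
\]
For each $x'$, the function $G(x,\ell(x),x')$ is $o(1)$-close, on a fixed disc, to a function with a nondegenerate critical point. Hence it equals
\[
g(x')+(\kappa+o(1))(x-c(x'))^2
\]
near its critical point $c(x')$, with a constant $\kappa\ne0$. We have $g(V)=0$, and $g'(x')=-\partial_{x'}\XX(x',y(x'))$, where $y(x')$ is the height of the image of the critical point.

Let $s=|g'(V)|=o(1)$. By Harnack's inequality and the Koebe Lemma, $|\partial_{x'}\XX|\le s^{3/4}$ at all the points concerned. So $c(x')-c=O(s^{3/4}|x'-V|)$, and the same bound holds for $y(x')-y(V)$. By Harnack's inequality again, we may replace $y(x')$ by $y(V)$ in the formula for $g'$, at the price of a factor $1+o(1)$. The Koebe Lemma for $\XX(\cdot,y(V))$ now gives (1), with $\lambda=-\kappa/g'(V)$. Statement (2) follows from the same equation.

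For (3), join $\ell''$ to $\ell'$ by a segment of graphs. Along it the critical value has derivative $-G_y\cdot(\ell'-\ell'')/G_{x'}$, evaluated at the moving critical point. Since $\Phi$ is a diffeomorphism, $G_y$ is close to a nonzero constant. By \ref{B2}, the value of $\ell'-\ell''$ at that point is $(1+o(1))(\ell'-\ell'')(c)$.
\end{proof}

\section{The Tangencies of the Lorenz Equations}\label{tang}

The goal of this section is to find admissible parameters for a return map of \eqref{lorenz}. Multiply time by $\sigma+1$ and put
\[
x=\frac{X}{\sqrt2(\sigma+1)},\qquad w=\frac{\sigma(r-1-Z)+X^2/2}{(\sigma+1)^2}.
\]
The equations become
\begin{equation}\label{scaled}
\ddot x+\dot x=wx-x^3,\qquad \dot w=\eps\nu(w)-(2-\eps q_2)x^2,
\end{equation}
where $\nu(w)=1+\eps(q_3-q_1w)$ and
\[
\eps^2q_1=\frac b{\sigma+1},\qquad \eps q_2=\frac{2+b}{\sigma+1},\qquad \eps(1+\eps q_3)=\frac{b\sigma(r-1)}{(\sigma+1)^3}.
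\]
We fix a small $\eps>0$ and use $q=(q_1,q_2,q_3)$, in a bounded set, as the parameter. If $q_1,q_2>0$ and $\eps$ is small, these formulas define positive $(\sigma,r,b)$, and $q\mapsto(\sigma,r,b)$ is a local diffeomorphism. The symmetry is $\iota(x,\dot x,w)=(-x,-\dot x,w)$.

Near the axis $x=\dot x=0$ the variable $w$ increases slowly. For $h>0$, the growth rate at $w=h$, the decay rate at $w=-h$ and the frequency at $w=-h<-\frac14$ are
\[
\mu(h)=\sqrt{h+\tfrac14}-\tfrac12,\qquad \gamma(h)=\tfrac12-\operatorname{Re}\sqrt{\tfrac14-h},\qquad \omega(h)=\sqrt{h-\tfrac14}.
\]
For $v>\frac14$ put
\[
M(v)=\int_0^v\mu=\frac{\mu(v)^2}2+\frac{2\mu(v)^3}3,\qquad \Gamma(v)=\int_0^v\gamma=\frac v2-\frac1{12},
\]
and define the increasing function $g$ by $M(g(v))=\Gamma(v)$. The equation $g(v)=v$ reads $8\mu^3-6\mu+1=0$. It has a solution $v_*\approx1.35$, with $\mu(v_*)=\cos(2\pi/9)$. Since $g'(v_*)=1/(2\mu(v_*))<1$, we have $v_*<g(v)<v$ for $v$ slightly larger than $v_*$. Fix an open interval $W\ni v_*$ so small that
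\begin{equation}\label{Wsmall}
|M(v')-\Gamma(v)|<10^{-8}\qquad\text{for } v,v'\in W .
\end{equation}

The next lemma describes the fast jump.

\begin{lem}\label{jump}
Consider $\ddot x+\dot x=wx-x^3$, $\dot w=-(2-\eta)x^2$. For $v>0$ and small $\eta$, the solution with $x\sim e^{\mu(v)t}$ and $w\to v$ as $t\to-\infty$ converges to the point of the axis with
\[
w=-v+\eta J(v)/v+O(\eta^2).
\]
The function $J$ is analytic on $(0,\infty)$ and $0<J(v)\le v^2$. For $\eta=0$ we have $\int x\,dt=\pi/\sqrt2$.
\end{lem}

\begin{proof}
Let $y=x+\dot x$ and $z=w-x^2$. Then $\dot y=xz$ and $\dot z=-2xy+\eta x^2$. For $\eta=0$ we can write $z=v\cos\phi$ and $\sqrt2y=v\sin\phi$. Then $\dot\phi=\sqrt2x$ and $\ddot\phi+\dot\phi=v\sin\phi$. This is a damped pendulum, which falls from $\phi=0$ to $\phi=\pi$. So $w\to-v$, $\int x=\pi/\sqrt2$ and $\int x^2=v$. The convergence at both ends is exponential, so the connection depends analytically on $(v,\eta)$.

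In general $(z^2+2y^2)^{\textstyle\cdot}=2\eta zx^2$, and $\int zx^2=\int x\dot y=-\int\dot x^2$. This gives the expansion, with $J=\int\dot x^2$ at $\eta=0$. Finally $J=-\int zx^2\le v\int x^2=v^2$.
\end{proof}

We use the section $w=0$ near the axis. For $v\in W$, the \emph{coordinates at level $v$} are $(u,m)$, where
\[
x=\pm e^{-M(v)/\eps-u},\qquad \dot x=mx,\qquad |m|<\sqrt\eps .
\]
The sign defines the sides $\Sigma_\pm$. Put
\[
N(v)=\frac1{\omega(v)}\int_{1/4}^v\omega(h)(q_3+q_1h)\,dh,\qquad I(v)=\int_0^v\gamma(h)(q_3+q_1h)\,dh,
\]
\[
\zeta=\frac1{\mu(v)}\Big(u+\int_0^v\mu(h)(q_3-q_1h)\,dh\Big)-q_2\frac{J(v)}v .
\]

\begin{prop}\label{return}
Fix $v\in W$ and $R>0$. There are real numbers $a,\varphi$, depending only on $(v,\eps)$ and with $a$ bounded, such that the following holds as $\eps\to0$, uniformly for complex $|u|,|q|\le R$ and $|m|<\sqrt\eps$. The point $(u,m)\in\Sigma_+$ at level $v$ returns to $w=0$, after one jump, at a point $(x_1,\dot x_1)$ with
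\begin{align}
x_1&=e^{-\Gamma(v)/\eps-\zeta/2+I(v)+a}\,\big(\sin\psi+o(1)\big),\qquad \psi=\omega(v)\big(\zeta-N(v)\big)+\varphi,\label{amp}\\
\dot x_1&=O(\eps)\,x_1+O\big(e^{-(\Gamma(v)+1/10)/\eps}\big).\label{slope}
\end{align}
The return point depends holomorphically on $(u,m,q)$. The return time is $(2v+o(1))/\eps$, and along the orbit $\int x\,dt=\pi/\sqrt2+o(1)$.
\end{prop}

\begin{proof}
The proof has three parts. Let $T=10\log(1/\eps)$. While $|x|+|\dot x|=O(\eps^5)$, the function $x$ solves $\ddot x+\dot x=(\bar w+O(\eps^{10}))x$, where $\bar w$ is a solution of $\dot{\bar w}=\eps\nu(\bar w)$. Over a time $O(1/\eps)$ the error term changes the solution by $o(1)$ relative to its envelope. So in the first and third parts we may use the linear equation. For complex data all times below are within $O(1)$ of the real axis.

\medskip
First we follow the growth. The Liouville--Green approximation \cite[Ch.~6]{O} shows that the linear solution is
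\[
x=(1+o(1))\,(1+4\bar w)^{-1/4}\exp\Big(-\frac{M(v)}\eps-u+\int_0^{\bar w}\frac{\mu(h)\,dh}{\eps\nu(h)}\Big),
\]
and that $\dot x/x=\mu(\bar w)+O(\eps)$ after an initial layer. Place the origin of time at the moment when this linear solution equals $1$. The value $v_1$ of $\bar w$ at that moment satisfies
\[
v_1=v+\frac\eps{\mu(v)}\Big(u+\int_0^v\mu(h)(q_3-q_1h)\,dh+\tfrac14\log(1+4v)\Big)+o(\eps).
\]
At time $-T$ we have $x=e^{-\mu(v)T}(1+O(\eps T^2))$, $\dot x/x=\mu(v)+O(\eps T)$ and $w=v_1-\eps T+O(\eps^2T)$.

\medskip
Next we compare the solution on $[-T,T]$ with the connection $(x_0,w_0)$ of Lemma \ref{jump} for $\eta=0$. Let $e(t)=\min(e^{\mu(v)t},e^{-t/2})$, and use the variables $(x/e,\dot x/e,w)$. In these variables the connection is bounded. Consider the variational equation along it. Up to exponentially small terms, the block for the first two variables has eigenvalues $0$ and $-1-2\mu(v)$ for $t<0$, and $\pm i\omega(v)$ for $t>0$. These two variables are driven by $w$ with bounded coefficients, and they drive $w$ with coefficients $O(e^2)$. So solutions of the variational equation grow at most polynomially in forward time. By Gronwall's inequality, the solution equals the connection, plus a first order term $O(\eps T^C)$, plus a remainder $O(\eps^2T^C)$.

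We need the first order term of $w(T)$. The initial errors in $x$ and $\dot x$ amount to a shift of time and do not affect the landing point. The changes in the initial level and in the coefficient of $x^2$ contribute $-(v_1-v)+\eps q_2J(v)/v$, by Lemma \ref{jump}. To treat the drift, write $w=\eps t+\tilde w$. This leaves the forcing $\eps tx_0$ in the equation for $x$. The response of $x$ is $O(\eps(1+t^2)e(t))$, so that of $\tilde w$ converges to $\eps$ times a real constant depending only on $v$. Altogether
\[
w(T)=-H+\eps T+o(\eps),\qquad H=v+\eps\big(\zeta+\mathrm{const}(v)\big).
\]
Since $x_0$ spirals into a focus, at time $T$ the pair $(x,\dot x)$ agrees, up to $o(e^{-T/2})$, with $C_ve^{-t/2}\sin(\omega(v)t+\varphi_v)$ and its derivative. Here $C_v>0$ and $\varphi_v$ is real.

\medskip
Finally we follow the decay. With $\bar w$ as independent variable, $y=e^{t/2}x$ solves $\eps^2\nu(\nu y')'=(\bar w+\frac14)y$. This equation has one simple turning point, and the uniform Airy approximation \cite[Ch.~11]{O} applies. At $\bar w=0$, the component of $x$ along the dominant solution is
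\[
\mathrm{const}(v)\exp\Big(-\int_0^H\frac{\gamma(h)\,dh}{\eps\nu(-h)}\Big)\Big(\sin\Big(\int_{1/4}^H\frac{\omega(h)\,dh}{\eps\nu(-h)}+\mathrm{const}(v)\Big)+o(1)\Big).
\]
Expanding the two integrals gives \eqref{amp}. The dominant solution has logarithmic derivative $\mu(0)+O(\eps)=O(\eps)$. The recessive component is smaller than the envelope by a factor $e^{-(1/6+o(1))/\eps}$, because $\int_{-1/4}^0\sqrt{1+4w}\,dw=\frac16$. This gives \eqref{slope}. The last two assertions follow from the description of the orbit.
\end{proof}

The following linear forms in $q$ will turn out to be the splitting parameters. For $v\in W$ write $g=g(v)$ and $s=\mu(g)$, and let
\[
L_v(q)=\tfrac12N(v)-I(v)-sN(g)+\int_0^g\mu(h)(q_3-q_1h)\,dh-q_2\,\frac{sJ(g)}g .
\]

\begin{lem}\label{indep}
Every subinterval of $W$ contains three points $v$ for which the forms $L_v$ are linearly independent.
\end{lem}

\begin{proof}
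It suffices to show that the coefficients of $q_1,q_2,q_3$ are linearly independent functions of $s$. We have $g=s+s^2$ and $v=\frac16+s^2+\frac43s^3$. Also
\[
N(v)=\tfrac23(v-\tfrac14)\,q_3+\big(\tfrac25(v-\tfrac14)^2+\tfrac16(v-\tfrac14)\big)q_1,
\]
\[
I(v)=\Gamma(v)\,q_3+\big(\tfrac14v^2+\mathrm{const}\big)q_1 .
\]
The coefficient of $q_1$ in $L_v$ is therefore a polynomial in $s$ of degree $6$, with leading coefficient $(\frac15-\frac14)\frac{16}9$. Since $\Gamma(v)=M(g)$, the coefficient of $q_3$ is
\[
\tfrac13(v-\tfrac14)-\tfrac23s(g-\tfrac14).
\]
This is a polynomial of degree at most $3$, equal to $-\frac1{36}$ at $s=0$. By Lemma \ref{jump}, the coefficient of $q_2$ is analytic on $(0,\infty)$, negative, and at most $s^2+s^3$ in modulus.

A linear relation between the three coefficients extends to all $s>0$. Letting $s\to\infty$ removes the first, and letting $s\to0$ removes the one of $q_3$. The remaining one is not zero.
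\end{proof}

\begin{prop}\label{admissible}
For all small $\eps$, the return map of \eqref{scaled} has an admissible parameter $q$ with $q_1,q_2>0$. These parameters stay in a compact subset of $\{q_1,q_2>0\}$ as $\eps\to0$.
\end{prop}

\begin{proof}
We work with boxes $|u|<R$, $|m|<\sqrt\eps$ at finitely many levels, where $R$ is large compared to the range of $q$. By \eqref{amp}, the set $x_1=0$ in a box at level $v$ consists of vertical curves $o(1)$-close to the zeros of $\sin\psi$. We call them \emph{cusps}.

Let $v'\in W$ with $v'>g(v)$. The return point lies at level $v'$ precisely when the last factor in \eqref{amp} has size comparable to $e^{-(M(v')-\Gamma(v))/\eps}$. By Rouch\'e's theorem, on each side of each cusp there is an exponentially thin vertical strip which is mapped across the box at level $v'$. By \eqref{slope} and \eqref{Wsmall}, its image lies in $m=O(\eps)$. So these maps have the cross form of a branch, and they are uniformly hyperbolic. One of the two strips is sent to $\Sigma_+$ and the other to $\Sigma_-$.

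Choose $v_0\in W$ with $v_0>v_*$. Two adjacent cusps at level $v_0$, with $v'=v_0$, give a horseshoe $\Lambda\subset\Sigma_+$ with a fixed point $Q$. The strips which are sent to $\Sigma_-$ give \ref{F2}. By Liouville's formula, the Jacobian of the return map on $\Lambda$ is $e^{-(2v_0+o(1))/\eps}$. By \eqref{Wsmall} and Cauchy's estimate, the norm of its derivative is at most $e^{2\cdot10^{-8}/\eps}$. This proves \ref{F1}.

Use Lemma \ref{indep} to choose three levels $v\in(g(v_0),v_0)$ with independent forms $L_v$. For each of them $W^u(Q)$ contains a horizontal graph across the box at level $v$. Since $v_0>g(g(v))$, the manifold $W^s(Q)$ contains a vertical curve exponentially close to each cusp at level $g=g(v)$. All these connections can be taken in $\Sigma_+$.

Consider the part of the horizontal graph on which $\psi$ lies in a compact subset of $(0,\pi)$ modulo $2\pi$. It is mapped to level $g$. By \eqref{amp}, the new $u$-coordinate is
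\[
\frac{\psi}{2\omega(v)}-\log\sin\psi+\tfrac12N(v)-I(v)+\mathrm{const}+o(1).
\]
This has a nondegenerate minimum where $\cot\psi=1/(2\omega(v))$. The cusps at level $g$ are located at
\[
u=sN(g)+q_2\frac{sJ(g)}g-\int_0^g\mu(h)(q_3-q_1h)\,dh+\mathrm{const}+\frac{\pi s}{\omega(g)}\,n+o(1),\qquad n\in\mathbb Z .
\]
The constants do not depend on $q$, and all error terms are holomorphic. So the image of $W^u(Q)$ has a quadratic fold, and its splitting parameter with respect to $W^s(Q)$ is
\[
L_v(q)+\mathrm{const}+\frac{\pi s}{\omega(g)}\,n+o(1)
\]
in the $C^1$ sense.

By choosing the three integers $n$ we can make the three affine parts vanish at a point within a fixed distance of any prescribed $q^*$. Take $q_1^*$ and $q_2^*$ large. The Implicit Function Theorem gives \ref{F3} at a parameter with $q_1,q_2\ge1$.
\end{proof}

\section{The Construction of the Example}\label{construc}

In this section $f$ is any family with an admissible parameter, and we use the objects of \S\ref{prelim}. After these are fixed we choose a small $\xi>0$, then a large integer $k_0$, and finally a large $A$. The constants in $C$, $O(\cdot)$ and $\asymp$ do not depend on $\xi$, $k_0$, $A$ or the step of the construction. The symbol $o(1)$ refers to $A\to\infty$, uniformly in the step.

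The wandering box will have width about $\rho_k=e^{-A_k}$ when it reaches the $k^{\text{th}}$ fold, where
\[
(A_0,\dots,A_5)=A\cdot(10,19,37,55,75,96),\qquad A_{k+1}=\tfrac65A_k\quad(k\ge5).
\]
The fold squares this width, so we can afford an expansion by $e^{n_k}$, with $n_k=2A_k-A_{k+1}$, before the next fold. Note that $A_k/19\le n_k<A_k$. Put
\[
s_k=e^{-n_k/2},\qquad \eta_k=\rho_k^{10^4},\qquad \alpha_k=A_k/500,\qquad i(k)=\max(0,k-16).
\]
By \ref{B3}, any leaf of $\LL$ can be reached with precision $\eta_{k+1}$ at a cost of at most $\alpha_k$. Also $\eta_l\le\rho_k^{100}$ for $l\ge i(k)$.

An orbit which passes fold $l$ at distance $h$ from the critical point passes fold $l+1$ at distance about $e^{n_l}h^2$. If this distance reaches size $1$ just before fold $j+1$, then at fold $l\le j$ it was about
\[
h^j_l=\exp\big(-A_l+2^{l-j-1}A_{j+1}\big).
\]
Indeed,
\begin{equation}\label{hrec}
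h^j_{j+1}=1,\qquad h^j_l=s_l\,(h^j_{l+1})^{1/2}.
\end{equation}
As $j\to\infty$, the number $h^j_l$ decreases to $\rho_l$. For $k\ge3$ and $i=i(k)$ define $E_k$ by
\[
e^{E_k}=e^{n_i}/h^{k-2}_{i+1},\qquad\text{that is,}\qquad E_k=2A_i-2^{i-k+2}A_{k-1}.
\]
This will be the cost of passing a second time through the folds $i+1,\dots,k-2$. The numbers were chosen so that
\begin{equation}\label{budget}
E_k+\tfrac12A_{k-1}+\tfrac14A_k+5\alpha_k\le n_k\qquad(k\ge3).
\end{equation}
For $k=3,\dots,7$, in units of $A$, the left side is at most $34.3$, $53.25$, $73.1$, $91.96$, $109.95$. The right side is at least $35$, $54$, $76.8$, $92.16$, $110.59$. For $k\ge8$ we have $E_k\le2A_i\le0.121A_k$, and $0.121+\frac5{12}+\frac14+\frac1{100}<\frac45$.

\medskip

The $k^{\text{th}}$ \emph{link} consists of a leaf $\ell_k\in\LL$, a fold $\Phi_k$ and a branch $\ba_k$. Let $F_k^\ell$ be the associated map of Lemma \ref{fold}, and $F_k=F_k^{\ell_k}$. The links $0,1,2$ use the three folds of \ref{B4}. For $k\ge3$ and $i=i(k)$ we take $\Phi_k=\Phi_i$, and $\ba_k$ will begin with $\ba_i$. We let $c_k$ and $v_k$ be the critical point and the critical value of $F_i^{\ell_k}$, and put
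\[
t_k=F_{k-2}\circ\dots\circ F_{i+1}(v_k).
\]
Note that $c_k$ and $t_k$ are defined before $\ba_k$ is chosen.

We will construct nested open sets of complex parameters $\QQ_0=\QQ_1=\QQ_2\supset\QQ_3\supset\cdots$. Each is invariant under conjugation, and all functions below are real at real parameters. For $k\ge3$, property $\mathcal P(k)$ states that $\ell_0,\dots,\ell_k$, $\ba_0,\dots,\ba_{k-1}$ and $\QQ_k$ have been chosen so that the following holds.

\begin{itemize}
\item $P_1(k)$: For $l<k$, the branch $\ba_l$ is defined over $\QQ_l$, and its horizontal curves are $\eta_{l+1}$-close to $\ell_{l+1}$. On $\QQ_{l+1}$ the map $F_l$ has the form \eqref{normal}. Its coefficient $\lambda_l$ is constant up to a factor $1+O(\delta)$, and $|\lambda_l|\asymp e^{n_l}$. Its critical point and critical value are within $O(\rho_l^{10})$ of $c_l$ and $c_{l+1}+e_l$, where the \emph{error} $e_l$ is a holomorphic function.

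\item $P_2(k)$: The errors $(e_{k-3},e_{k-2},e_{k-1})$ map $\QQ_k$ biholomorphically onto the polydisc with center $0$ and radii
\[
\xi s_{k-2}s_{k-1}^{1/2},\qquad s_{k-1}/\xi,\qquad \delta .
\]
We denote the center of $\QQ_k$ by $p_k$.

\item $P_3(k)$: In these coordinates, every holomorphic $h:\QQ_{k-1}\to\DD$ satisfies on $\QQ_k$
\[
\Big|\frac{\partial h}{\partial e_{k-3}}\Big|\le\frac{10}\delta\cdot\frac{\xi}{s_{k-2}},\qquad
\Big|\frac{\partial h}{\partial e_{k-2}}\Big|\le\frac{10}\delta,\qquad
\Big|\frac{\partial h}{\partial e_{k-1}}\Big|\le\frac{10}\delta\, s_{k-1}.
\]

\item $P_4(k)$: For $l\le k-4$ we have on $\QQ_k$
\[
|e_l|\le\tfrac12\xi\rho_{l+1}+Cs_{l+1}\big(|e_{l+1}|+s_{l+2}|e_{l+2}|\big).
\]

\item $P_5(k)$: The leaf $\ell_k$ is given by Lemma \ref{leaf} below. Some curve of $\cS$ meets $\ell_{k-1}$ at a point with first coordinate $z_k$ such that, at $p_k$,
\[
|t_k-z_k|\le\exp\big(-\tfrac12A_{k-1}-\tfrac12\alpha_{k-1}\big).
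\]
\end{itemize}

By $P_2$ and $P_3$, the set $\QQ_k$ has Kobayashi diameter at most $e^{-cA_k}$ in $\QQ_{k-1}$, for an absolute $c>0$. So Harnack's inequality applies on $\QQ_k$ to bounded nonvanishing functions on $\QQ_{k-1}$ of size $e^{-O(A_k)}$. In particular, costs are constant on $\QQ_k$ up to $o(1)$.

The next three lemmas prepare the induction.

\begin{lem}\label{errors}
If $\mathcal P(k)$ holds, then $|e_l|\le\xi h^{k-1}_{l+1}$ on $\QQ_k$ for all $l\le k-3$.
\end{lem}

\begin{proof}
Write $h_l=h_l^{k-1}$. By $P_2(k)$ and \eqref{hrec} we have $|e_{k-3}|\le\xi h_{k-2}$ and $|e_{k-2}|\le h_{k-1}/\xi$. Use downward induction on $l$. By $P_4(k)$ and \eqref{hrec},
\[
|e_l|\le\tfrac12\xi\rho_{l+1}+\frac C\xi\,s_{l+1}h_{l+2}=\tfrac12\xi\rho_{l+1}+\frac C\xi\,h_{l+1}h_{l+2}^{1/2}.
\]
Now use $\rho_{l+1}\le h_{l+1}$ and $h_{l+2}\le s_{l+2}=o(1)$.
\end{proof}

The next lemma turns a second passage through a sequence of links into a branch. The constant $c_0>0$ in it is fixed in Lemma \ref{leaf}.

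\begin{lem}\label{edge}
Let $i<j$. Suppose that on a polydisc of parameters the links $i,\dots,j$ are as in $P_1$, that $e_j=o(1)$, and that $|e_l|\le\xi h^j_{l+1}$ for $i\le l<j$. Let $d$ be real, of the sign of $\lambda_j$, with $c_0\le|d|\le2\delta$. Let $\bw$ be a branch such that $\chi_\bw(\DD)$, taken on $\ell_{j+1}$, stays within $|d|/100$ of $c_{j+1}+d$.

Then $\ba_i$, followed by the links $i+1,\dots,j$ and by $\bw$, defines a branch over the polydisc. It can be made to pass $c_{i+1}$ on either side. For $i=0$ its cost is at most $|\bw|+O(A+j)$.
\end{lem}

\begin{proof}
Put $x_{j+1}=c_{j+1}+d$, and solve $F_l(x_l)=x_{l+1}$ for $l=j,\dots,i+1$. By \eqref{normal}, the numbers $u_l=x_l-c_l$ satisfy
\[
\lambda_lu_l^2=u_{l+1}\big(1+O(\delta)+O(\xi)\big).
\]
For $l>i+1$ choose the square root for which $u_l$ has the sign of $\lambda_{l-1}$ at real parameters. Then all $x_l$ are real there. Taking a square root halves the logarithmic errors, so $|u_l|\asymp h^j_l$ uniformly in $j-i$.

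Let $\Delta_l$ be the disc with center $x_l$ and radius $|u_l|/10$. Squaring nearly doubles relative radii. Hence $F_l$ maps $\Delta_l$ univalently over a definite neighborhood of $\Delta_{l+1}$, with derivative $\asymp h^j_{l+1}/h^j_l$.

Fix a horizontal line in $\BB$. Its image under $\ba_i$ is a graph over $\DD$ which is $\eta_{i+1}$-close to $\ell_{i+1}$. By Lemma \ref{fold}(2), link $l$ maps a graph over $\Delta_l$ which is $\eta_l$-close to $\ell_l$ onto a curve containing a graph over $\Delta_{l+1}$. The new graph is $\eta_{l+1}$-close to $\ell_{l+1}$. The last graph meets each vertical curve of $\bw$ exactly once. This defines the functions $\XX$ and $\YY$, holomorphically in all variables.

For $i=0$ the derivatives telescope, and the cost is at most $n_0+\log(1/h^j_1)+|\bw|+O(j)$.
\end{proof}

The choice of a new leaf does not require moving the parameter.

\begin{lem}\label{leaf}
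Let $k\ge3$. Suppose that the links $0,\dots,k-2$ are as in $P_1$, that $|e_l|\le\xi h^{k-2}_{l+1}$ on $\QQ_{k-1}$ for $l\le k-4$, and that $\diam\QQ_{k-1}\le e^{-cA_k}$. Let $p'\in\QQ_{k-1}$ be real, with $e_{k-3}=e_{k-2}=0$. If $\tau$ is large enough in terms of $\delta,\tau_0,C_0$, then there is a leaf $\ell_k\in\LL$ with the following properties.
\begin{enumerate}
\item At $p'$ we have $t_k\in K(\ell_{k-1})$ and $2c_0\le|t_k-c_{k-1}|\le\delta$. Here $c_0>0$ depends only on $\delta$ and $C_0$.
\item The function $c_k$ is holomorphic on $\QQ_{\max(k-2,2)}$. Where $|e_{k-3}|<\xi s_{k-2}$ we have
\[
t_k(p)=\Theta(e_{k-3}(p),p),
\]
with $\Theta$ holomorphic and bounded by $1$ on $\{|u|<\xi s_{k-2}\}\times\QQ_{k-1}$.
\item There is a real $B$ with $|B|\asymp1/s_{k-2}$ and $|\partial_u\Theta-B|\le|B|/10$.
\item The derivative of $F_{k-2}\circ\dots\circ F_{i+1}$ at $v_k$ is $\asymp1/h^{k-2}_{i+1}$, where $i=i(k)$.
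\end{enumerate}
\end{lem}

\begin{proof}
At $p'$, let $V_i$ be the critical value of $F_i$. By \ref{B2} and Lemma \ref{fold}(3), for any small $d$ there are leaves $\ell$ near $\ell_i$ whose critical values $V_i(\ell)$ form a Cantor set $Z$ of thickness at least $\tau_0/2$, on one side of $V_i$. Its diameter, and the distances of its points to $V_i$, lie in $[d/(4C_0),d]$.

Choose $d$ so that the maps $u\mapsto\lambda_lu^2$, for $l=i+1,\dots,k-2$, send $d$ to $\pm\delta/2$. Then $d\asymp h^{k-2}_{i+1}$. Along the true orbit of a point in the convex hull of $Z$, the offsets $u_l$ from $c_l$ satisfy
\begin{equation}\label{offsets}
u_{l+1}=\lambda_lu_l^2\,(1+O(\delta))+e_l+O(\rho_l^{10}),\qquad |u_l|\asymp h^{k-2}_l .
\end{equation}
The errors $e_l$ have relative size $O(\xi)$, and there are at most $14$ steps. So on this interval $F_{k-2}\circ\dots\circ F_{i+1}$ is a diffeomorphism whose distortion is bounded in terms of $C_0$ alone.

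The image of $Z$ is therefore a Cantor set with thickness at least $\tau_1$ and diameter at least $2c_0$. Its points lie at distances between $2c_0$ and $\delta$ from $c_{k-1}$. Here $\tau_1$ and $c_0$ depend only on $\delta,\tau_0,C_0$. This set lies in the convex hull of $K(\ell_{k-1})$, whose gaps are shorter than $1/\tau$. Take $\tau>\max(2/\tau_1,100/c_0)$. The Gap Lemma gives a leaf $\ell_k$ satisfying (1).

The function $\ell_k-\ell_i$ does not vanish and has size $\asymp e^{-E_k}$. By Harnack's inequality its value at $c_i$ is constant, up to a factor $1+o(1)$, on $\QQ_{\max(k-2,2)}$. Lemma \ref{fold} then shows that $c_k$ and $v_k$ are holomorphic there, and that $v_k-V_i$ is constant up to a factor $1+O(\delta)$.

Let $x_{k-2}=F_{k-3}\circ\dots\circ F_{i+1}(v_k)$. By \eqref{offsets}, the function $x_{k-2}-e_{k-3}-c_{k-2}$ is holomorphic on all of $\QQ_{k-1}$. It has size $\asymp s_{k-2}$ and is constant up to a factor $1+O(\delta)+O(\xi)$. Put
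\[
\Theta(u,p)=F_{k-2}(x_{k-2}-e_{k-3}+u).
\]
Statements (2), (3) and (4) follow from \eqref{normal} and \eqref{offsets}.
\end{proof}

Since $E_k\ge n_{i(k)}$, all the leaves $\ell_k$ are $o(1)$-close to $\ell_*$, as Lemma \ref{fold} requires. We can now start the induction.

\begin{lem}\label{start}
Property $\mathcal P(3)$ can be achieved, with $\QQ_2$ contained in an $e^{-cA}$-neighborhood of $p_*$.
\end{lem}

\begin{proof}
Let $\ell_0=\ell_1=\ell_2=\ell_*$. For $j=0,1,2$, let $\bb_j$ be a power of $\bp$ of cost $\alpha_j+O(1)$, followed by a branch which reaches $\ell_*$ with precision $\eta_{j+1}$. Let $c_j$ be the critical point of $\Phi_j$ followed by $\bb_j$, on $\ell_*$. For $j=0,1$, let $\ba_j$ consist of $\bb_j$, a power of $\bp$, and again a branch reaching $\ell_*$ with precision $\eta_{j+1}$. Choose the power so that $|\ba_j|=n_j+O(1)$. Let $V_j$ be the critical value of $F_j$ and put $e_j=V_j-c_{j+1}$.

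Let $V$ be the critical value of $\Phi_2$ followed by $\bb_2$. Let $z_P$ be the first coordinate of $\gamma_P\cap\ell_*$. Prescribing $(V_0,V_1,V)$ amounts to three equations $\mu_j(p)=O(e^{-\alpha_j})$, with holomorphic right sides. By \ref{B4} they have a unique solution, which is $O(e^{-cA})$-close to $p_*$. So $(V-z_P,e_0,e_1)$ are coordinates. Let $\QQ_2$ be the polydisc with radii $(\delta,s_1/\xi,\delta)$ in these coordinates.

Choose $\ell_3$ by Lemma \ref{leaf}, with $p'$ the center of $\QQ_2$. Let $\ba_2=\bb_2\bw$, where $\bw$ is a power of $\bp$ followed by a branch reaching $\ell_3$ with precision $\eta_3$, and $|\ba_2|=n_2+O(1)$. Since $n_2=19A>\frac12A_2+4\alpha_2$, this power of $\bp$ has cost at least $\frac12A_2+\alpha_2$. Define $e_2$ and $\QQ_3$ by
\[
V=\chi_\bw(c_3+e_2),
\]
with $(e_0,e_1,e_2)$ in the polydisc of $P_2(3)$. On $\QQ_3$, the coordinate $V-z_P$ and its derivative with respect to $e_2$ are $O(e^{-A_2/2-\alpha_2})$. Cauchy's estimate on $\QQ_2$ now gives $P_3(3)$ and $P_5(3)$. Property $P_1(3)$ follows from Lemma \ref{fold}, and $P_4(3)$ is empty.
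\end{proof}

The main step of the construction is the following. The branch $\bw_2$ in it is free, and will be used to control the statistics.

\begin{prop}\label{step}
Suppose that $\mathcal P(k)$ holds. There is a basic branch $\bw_1$ such that, for every branch $\bw_2$ over $\QQ_{k-1}$ of cost at most $\alpha_k$, property $\mathcal P(k+1)$ can be achieved. The branch $\ba_k$ consists of $\ba_{i(k)}$, the links $i(k)+1,\dots,k-2$, the branches $\bw_1$ and $\bw_2$, and a basic branch $\bw_3$. Both $\bw_1$ and $\bw_3$ have cost $O(A_k)$ and stay on one side.
\end{prop}

\begin{proof}
The proof has four parts. Put
\[
n=\tfrac12A_{k-1}+\tfrac14A_k+\alpha_k .
\]
Let $\bw_1$ be the branch of \ref{B1}, of cost $n+O(1)$, for the stable curve in $P_5(k)$. All functions $\chi$ below are taken on $\ell_{k-1}$. We will use the identity
\begin{equation}\label{buffer}
e^{-n}/s_{k-1}^{1/2}=\exp\big(-\tfrac12A_k-\alpha_k\big).
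\end{equation}

\medskip
In the first part we solve for the parameter. Let $\bw$ be any branch over $\QQ_{k-1}$ which begins with $\bw_1$. Let $c$ be holomorphic on $\QQ_{k-1}$, with $|c|<\frac14$. For $|e|<\delta$ consider on $\QQ_k$ the equation
\begin{equation}\label{solve}
\mathcal E:=t_k-\chi_\bw(c+e)=0 .
\end{equation}
By Lemma \ref{leaf} and $P_3(k)$, the derivative $\partial\mathcal E/\partial e_{k-3}$ is within $|B|/5$ of $B$, provided that $\xi$ is small. The derivatives with respect to $e_{k-2}$, $e_{k-1}$ and $e$ are $O(1)$, $O(s_{k-1})$ and $O(e^{-n})$. By $P_5(k)$, at $p_k$ we have $\mathcal E=O(\exp(-\frac12A_{k-1}-\frac12\alpha_{k-1}))$.

Let $(e_{k-2},e_{k-1},e)$ range over the polydisc of $P_2(k+1)$. By the contraction principle, \eqref{solve} has a unique solution $e_{k-3}$. Since $s_{k-2}e^{-A_{k-1}/2}=\rho_{k-2}$, it satisfies
\begin{equation}\label{solbound}
|e_{k-3}|\le o(\rho_{k-2})+Cs_{k-2}\big(|e_{k-2}|+s_{k-1}|e_{k-1}|\big).
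\end{equation}
This is $O(s_{k-2}s_{k-1})$, which is much smaller than the first radius of $\QQ_k$. So the solutions form a graph which is compactly contained in $\QQ_k$.

Let $\hat e=e_{k-3}/(\xi s_{k-2}s_{k-1}^{1/2})$ be the normalized first coordinate of $\QQ_k$. On the graph, by \eqref{buffer},
\[
\frac{\partial\hat e}{\partial e_{k-2}}=O\Big(\frac1{\xi s_{k-1}^{1/2}}\Big),\qquad
\frac{\partial\hat e}{\partial e_{k-1}}=O\Big(\frac{s_{k-1}^{1/2}}\xi\Big),\qquad
\frac{\partial\hat e}{\partial e}=O\Big(\frac{e^{-A_k/2}}\xi\Big).
\]
These are $o(\xi/s_{k-1})$, $o(1)$ and $o(s_k)$, respectively. Cauchy's estimate on $\QQ_k$ and the chain rule show that the graph satisfies $P_3(k+1)$. The bound \eqref{solbound} gives $P_4(k+1)$.

\medskip
In the second part we choose the next leaf. Let $p'$ be the solution of \eqref{solve} for $\bw=\bw_1$, $c=0$ and $e_{k-2}=e_{k-1}=e=0$. It is real. By Lemma \ref{errors} we can apply Lemma \ref{leaf}, with $k+1$ in place of $k$. This gives $\ell_{k+1}$, and a function $c_{k+1}$ which is holomorphic on $\QQ_{k-1}$.

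Let $\bw_3$ be a power of $\bp$ followed by a branch which reaches $\ell_{k+1}$ with precision $\eta_{k+1}$. Put $\bw=\bw_1\bw_2\bw_3$. Without the power of $\bp$, the cost of $\bw$ is at most $n+2\alpha_k+O(1)$. By \eqref{budget} this is less than $n_k-E_k$. So we can choose the power such that
\begin{equation}\label{pad}
|\chi_\bw'|\asymp e^{E_k-n_k}
\end{equation}
on $\{|x'|\le\frac12\}$, for all parameters in $\QQ_k$. Let $\QQ_{k+1}$ be the graph from the first part, for this $\bw$ and $c=c_{k+1}$, and let $e_k=e$. Then $P_2(k+1)$ holds.

\medskip
In the third part we check that the choice of $\bw$ has not spoiled the choice of the leaf. The two equations which define $p'$ and $p_{k+1}$ differ by $O(e^{-n})$. So these parameters differ only in the coordinate $e_{k-3}$, and by $O(s_{k-2}e^{-n})$. By \eqref{buffer}, their $\hat e$-coordinates differ by $O(\xi^{-1}\exp(-\frac12A_k-\alpha_k))$.

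At both parameters $e_{k-2}=0$, so $t_{k+1}=\Theta(0,\cdot)$, where $\Theta$ comes from Lemma \ref{leaf} for $k+1$. This function is holomorphic and bounded on $\QQ_k$. The same is true of the intersection $z_{k+1}$ of $\ell_k$ with the curve of $\cS$ that passes through $t_{k+1}$ at $p'$. Cauchy's estimate gives $P_5(k+1)$.

\medskip
The fourth part defines the link. Let $i=i(k)$. On $\QQ_k$, the set $\chi_\bw(\DD)$ is $o(1)$-close to $t_k$, and $t_k-c_{k-1}$ is constant up to $o(1)$. By Lemmas \ref{errors} and \ref{leaf}, we can apply Lemma \ref{edge} with $j=k-2$, on the side of $c_{i+1}$ which contains $v_k$. Let $\ba_k$ be the resulting branch over $\QQ_k$.

The orbits in question pass each fold $l>i$ within $\eta_l\le\rho_k^{100}$ of $\ell_l$. The remaining part of the branch magnifies such an error by at most $\rho_k^{-3}$. Hence, for parameters in $\QQ_{k+1}$ and $x$ near $c_k$,
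\[
F_k=\chi_\bw^{-1}\circ F_{k-2}\circ\dots\circ F_{i+1}\circ F_i^{\ell_k}+O(\rho_k^{50}).
\]
The first term has critical point $c_k$. By \eqref{solve}, its critical value is $c_{k+1}+e_k$. By Lemma \ref{leaf}(4) and \eqref{pad},
\[
|\lambda_k|\asymp e^{n_i}\cdot\frac1{h^{k-2}_{i+1}}\cdot e^{n_k-E_k}=e^{n_k}.
\]
By Lemma \ref{fold}(1), the Koebe Lemma and Harnack's inequality, $\lambda_k$ is constant on $\QQ_{k+1}$ up to a factor $1+O(\delta)$. This proves $P_1(k+1)$.
\end{proof}

\begin{thm}\label{example}
Arbitrarily close to any admissible parameter there is a parameter for which $f$ has a nonempty open set $U$ with the following properties.
\begin{itemize}
\item All iterates $f^n(U)$ are defined, are pairwise disjoint, and stay in a compact subset of the domain of $f$.
\item Each $f^n(U)$ lies on one side, and $\diam f^n(U)\to0$.
\item The frequency $\frac1n\#\{j<n: f^j(U)\subset\Sigma_+\}$ has upper limit at least $0.98$ and lower limit at most $0.02$.
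\end{itemize}
\end{thm}

\begin{proof}
Start with Lemma \ref{start} and apply Proposition \ref{step} repeatedly. We first specify the free branches $\bw_2$. Let $T_k$ be the length of link $k$, including its fold, and let $S_k=T_0+\dots+T_k$. Since $|\lambda_k|\asymp e^{n_k}$, we have $A_k=O(T_k)$.

For $k<k_0$ take $\bw_2$ to be empty. For $k\ge k_0$, apply Lemma \ref{edge} over $\QQ_{k-1}$ with $i=0$ and $j=k-3$. For the last branch in that lemma take one of bounded cost from \ref{B1}. The hypotheses hold by Lemma \ref{errors}. If necessary, append a flip, so that the resulting branch $\bb$ ends on the side on which it starts. Then $\bb$ has length $S_{k-3}+O(1)$ and cost $O(A+k)$.

Let $N_k$ be the least integer such that $\bb^{N_k}$ has length at least $k^2S_{k-1}$. Let $\bw_2$ be $\bb^{N_k}$, possibly preceded by a flip. The rest of link $k$ has length at most $S_{k-2}+O(A_k)=O(S_{k-1})$. Hence $S_k\le(k^2+C)S_{k-1}$ for all $k\geq 3$, and so $N_k=O(k^6)$. The cost of $\bw_2$ is therefore $O(k^6(A+k))$. This is less than $\alpha_k$ if $k_0$ is large, independently of $A$. So the choice is allowed.

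Let $\theta_k$ be the proportion of the points of link $k$ which lie on the side that this link visits less often. For $k<k_0$ we have $\theta_k=0$. If $k_0\le k<k_0+3$, then $\bb$ stays on one side. If $k\ge k_0+3$, then link $k-3$ fills all but a proportion $O(k^{-2})$ of $\bb$. In both cases the copies of $\bb$ all start on the same side, and they fill all but a proportion $O(k^{-2})$ of link $k$. Therefore
\[
\theta_k\le\theta_{k-3}+O(k^{-2}),
\]
and $\theta_k\le1/100$ for all $k$ if $k_0$ is large. Use the optional flip to make $\Sigma_+$ the dominant side of link $k$ for even $k$, and $\Sigma_-$ for odd $k$. Since $S_{k-1}/S_k\to0$, an orbit which follows all the links has the stated frequencies along the times $S_k$.

The sets $\QQ_k$ shrink to a real parameter $p$. By Lemma \ref{errors}, at $p$ we have $|e_l|\le\xi\rho_{l+1}$ for every $l$. Consider the real sets
\[
U_k=\big\{(x,y): |x-c_k|<2\xi\rho_k,\ |y-\ell_k(x)|<\eta_k\big\}.
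\]
Recall that $e^{n_k}\rho_k^2=\rho_{k+1}$. By Lemma \ref{fold} and $P_1$, link $k$ is defined on $U_k$ and sends it to points with
\[
|x-c_{k+1}|\le\big(C\xi^2+\xi+o(1)\big)\rho_{k+1}<2\xi\rho_{k+1}.
\]
These points are $\eta_{k+1}$-close to $\ell_{k+1}$. So link $k$ maps $U_k$ into $U_{k+1}$. Put $U=U_0$.

The intermediate iterates of $\ba_k$ are bounded holomorphic functions of $(x',y)\in\BB$. On the image of $U_k$ under the fold, both $x'$ and $y$ vary by $O(\rho_k)$. Hence $\diam f^n(U)\to0$. Finally, if two iterates of $U$ met, then the sequence of sides would be eventually periodic, and the frequencies would converge.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Fix a small $\eps$. Let $f$ be the return map of \eqref{scaled}, restricted to the boxes used in Proposition \ref{admissible} and their mirror images. By that proposition and Lemma \ref{dense}(2), there is an open set of positive $(\sigma,r,b)$ in which admissible parameters are dense. The parameters given by Theorem \ref{example} are then dense in it as well.

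Take such a parameter and its set $U$. Flowing $U$ for a short time gives an open subset of $\mathbb R^3$. By Proposition \ref{return}, the return times lie between two positive constants. In the original variables, the integral of $X$ over one return is $\pi+o(1)$ for a return starting in $\Sigma_+$, and $-\pi+o(1)$ for one starting in $\Sigma_-$. Here $o(1)$ refers to $\eps\to0$. By the last assertion of Theorem \ref{example}, the time average of $X$ has a positive upper limit and a negative lower limit.
\end{proof}

\begin{rem}
Generically unfolding tangencies of an area contracting saddle are dense in the open set of the Main Theorem. By \cite{N}, the Lorenz equations therefore have infinitely many attracting periodic orbits for a residual subset of it. So for these equations both the finiteness of physical measures and the existence of time averages fail on locally dense sets of parameters.
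\end{rem}

\end{document}
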